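\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Diffusion and radiation damping of a soliton]{Diffusion and radiation damping of a soliton in a weak random potential}
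\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the motion of a soliton of the one-dimensional focusing cubic nonlinear Schr\"odinger equation in a random potential of size $\lambda$, on the kinetic time scale $\lambda^{-2}$. The potential has a finite correlation time and is not assumed to vary slowly, so the soliton sheds a finite fraction of its mass. As $\lambda\to0$, its amplitude and velocity converge in law to an explicit diffusion process with radiation damping and recoil. The radiation obeys a linear Boltzmann equation fed by the soliton, and no further solitons are created. The result holds on arbitrary bounded intervals of kinetic time and for large data. When the correlation time is subsequently sent to infinity, it yields the transmission law predicted by Kivshar, Gredeskul, S\'anchez and V\'azquez and by Garnier.
\end{abstract}

\maketitle

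\section{Introduction}

\subsection{Overview of earlier results and heuristic discussion}

In a slowly varying potential, a soliton of the nonlinear Schr\"odinger (NLS) equation follows Newton's law to a good approximation \cite{FGJS,HZw}. Its mechanical energy can remain almost constant for very long times \cite{BM}. Abou Salem and Sulem \cite{AS} carried this picture over to a random potential $\lambda V(hx)$. They compared the soliton with a classical particle, to which the theorem of Kesten and Papanicolaou \cite{KP} and its extensions apply. In dimensions two and higher they obtained diffusion of the velocity, provided that $\lambda,h\to0$ and $|\log h|\lambda^{3/2+\alpha}\to\infty$ for some $\alpha>0$. In this regime the soliton is a point on the scale of the medium, and radiation damping is an error term.

The physics is different when the correlation length is fixed and only $\lambda$ tends to zero. The soliton then radiates at the rate $\lambda^2$, which is also the rate at which its velocity diffuses. By time $\lambda^{-2}$ the radiation carries a finite fraction of the mass, and the solution is far from the soliton manifold in $L^2$. For the cubic equation on the line there is a detailed formal theory of this regime, based on perturbation of the inverse scattering transform \cite{Ka,KM,BKKS}. In particular, Kivshar, Gredeskul, S\'anchez and V\'azquez \cite{KGSV} and Garnier \cite{Ga} derived closed equations for the mass and velocity of a soliton in a static random medium. These derivations rest on an \emph{adiabatic hypothesis}: the emitted radiation does not act back on the soliton.

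Rigorous work on randomly forced solitons has mostly relied on modulation theory; see \cite{dBF} for NLS and \cite{dBD,WH} for the Korteweg--de Vries (KdV) equation. The closest result known to us is that of Holmer and Zhang \cite{HZh}, for KdV with multiplicative noise that is white in time. They measure the speed by the eigenvalue of the Lax operator, and they obtain a closed stochastic equation up to a small multiple of the kinetic time, stopped at the exit from a small $H^1$ neighbourhood of the soliton manifold. Averaging over the whole kinetic time scale was carried out by Kuksin and Piatnitski \cite{KuP} for the damped and driven KdV equation on the circle, where no continuous spectrum is present.

In this paper we prove the adiabatic hypothesis for the cubic NLS equation on the line, in potentials with a finite correlation time, and we compute the limiting dynamics. There is no separation of spatial scales, and neither the radiated mass nor the kinetic time is assumed to be small. The proof uses integrability, and it uses the decorrelation of the potential in time. A static medium is reached only as an iterated limit. The strictly static problem at fixed correlation length, and its analogue in higher dimensions, are not settled here.

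\subsection{Description of the problem}

We consider
\begin{equation}\label{nls}
i\partial_t\psi=-\partial_x^2\psi-2|\psi|^2\psi+\lambda V(x,t)\psi,\qquad \psi(\cdot,0)=\psi_0\in H^1(\R).
\end{equation}
Here $V$ is a bounded, centered, stationary random field with a finite range of dependence in time. The precise assumptions (A1)--(A3) are listed in Section \ref{sec:model}. The power spectrum $S\ge0$ of $V$ is defined by
\[
R(x,t):=\E[V(x,t)V(0,0)]=\iint e^{i(qx-\omega t)}S(q,\omega)\,dq\,d\omega .
\]
The soliton with position $y$, velocity $v$, phase $\theta$ and amplitude $\nu$ is
\[
Q_\sigma(x)=e^{i(\frac v2(x-y)+\theta)}\,\nu\sech\nu(x-y),\qquad \sigma=(y,v,\theta,\nu).
\]
Its mass is $2\nu$.

The limiting dynamics is built from the density
\begin{equation}\label{emission}
e_{\nu,v}(k,q)=\frac{\pi^2q^4}{(k^2+\nu^2)^2}\,\sech^2\Big(\frac{\pi(k-q)}{2\nu}\Big)\,S(q,\,k^2+\nu^2+qv).
\end{equation}
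This is the rate at which the soliton absorbs momentum $q$ from the medium and emits mass at wave number $k$, measured in its rest frame. We define the damping rate, the recoil and the diffusion coefficient by
\begin{equation}\label{coeff}
\begin{gathered}
\Gamma=\frac12\iint e_{\nu,v}\,dk\,dq,\qquad
\Lambda=\frac1\nu\iint(q-k)\,e_{\nu,v}\,dk\,dq,\\
D=4\pi\int q^2\varrho_\nu(q)^2S(q,qv)\,dq,\qquad \varrho_\nu(q)=\frac{\pi q/2\nu}{\sinh(\pi q/2\nu)} .
\end{gathered}
\end{equation}
Let $(\nu(t),v(t))$ be the diffusion process with generator
\begin{equation}\label{generator}
\cG=\partial_v(D\,\partial_v\,\cdot\,)+\Lambda\,\partial_v-\Gamma\,\partial_\nu .
\end{equation}
Given a path of the parameters, the spectral density $f_t(k)$ of the radiation is defined by the linear Boltzmann equation
\begin{equation}\label{boltz}
\partial_tf_t=\cC f_t+E_{\nu(t),v(t)},
\end{equation}
where
\[
\cC f(k)=2\pi\int S(k'-k,k'^2-k^2)\big(f(k')-f(k)\big)dk',\qquad
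E_{\nu,v}(k)=\int e_{\nu,v}(k-\tfrac v2,q)\,dq .
\]

Our first theorem concerns data that are exact solitons. A version for large data, Theorem \ref{th:general}, is stated in Section \ref{sec:model}.

\begin{theorem}\label{th:main}
Assume (A1)--(A3), let $\psi_0$ be a soliton with amplitude $\nu_0$ and velocity $v_0$, and fix $T>0$. There are random parameters $\sigma^\lambda(t)=(y^\lambda,v^\lambda,\theta^\lambda,\nu^\lambda)(t)$, with $\nu^\lambda$ and $v^\lambda$ continuous, such that the decomposition
\[
\psi(\cdot,t/\lambda^2)=Q_{\sigma^\lambda(t)}+w^\lambda(t),\qquad 0\le t\le T,
\]
has the following properties as $\lambda\to0$.
\begin{itemize}
\item[(i)] The process $(\nu^\lambda,v^\lambda)$ converges in law in $C([0,T];\R^2)$ to the diffusion with generator \eqref{generator} started at $(\nu_0,v_0)$. Moreover,
\[
\sup_{t\le T}\Big|\lambda^2y^\lambda(t)-\int_0^tv^\lambda(s)\,ds\Big|\to0\quad\text{in probability}.
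\]
\item[(ii)] $\int_0^T\|w^\lambda(t)\|_{L^\infty}\,dt\to0$ in probability.
\item[(iii)] Let $f^\lambda$ solve \eqref{boltz} along the path $(\nu^\lambda,v^\lambda)$, with initial value $f_0=0$. For every $\varphi\in C_0(\R)$,
\[
\int_0^T\Big|\int\varphi(k)\big(|\widehat{w^\lambda}(t,k)|^2-f^\lambda_t(k)\big)dk\Big|\,dt\to0\quad\text{in probability}.
\]
\end{itemize}
\end{theorem}

Unless $V=0$ we have $\Gamma>0$ (Remark \ref{rem:coeff}). The squared $L^2$ norm of $w^\lambda$, which is asymptotic to $2(\nu_0-\nu^\lambda)$, is therefore of order one.

We now let the medium change more and more slowly in time. Put $S_0(q)=\int S(q,\omega)\,d\omega$, and for $v\ne0$ define
\[
q_*=-\frac{k^2+\nu^2}{v},\qquad
E^0(k)=\frac{\pi^2(k^2+\nu^2)^2}{|v|^5}\,\sech^2\Big(\frac{\pi(k-q_*)}{2\nu}\Big)S_0(q_*).
\]
Up to normalization, the system of \cite{KGSV,Ga} is
\begin{equation}\label{KG}
\dot\nu=-\frac12\int E^0(k)\,dk,\qquad \dot v=\frac1\nu\int(q_*-k)E^0(k)\,dk .
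\end{equation}

\begin{theorem}\label{th:static}
Let $(\bar\nu,\bar v)$ solve \eqref{KG} on $[0,T]$ with initial value $(\nu_0,v_0)$, and suppose that $\bar\nu>0$ and $\bar v\neq0$ on $[0,T]$. Let $(\nu^{\lambda,\eps},v^{\lambda,\eps})$ be the parameters given by Theorem \ref{th:main} for the potential $V(x,\eps t)$. Then, for every $c>0$,
\[
\lim_{\eps\to0}\ \limsup_{\lambda\to0}\ \Pb\Big(\sup_{t\le T}\big(|\nu^{\lambda,\eps}-\bar\nu|+|v^{\lambda,\eps}-\bar v|\big)>c\Big)=0 .
\]
\end{theorem}

As in \cite{Ka,KM,Ga,HZh}, our slow variables are scattering data. We work with the inverse transmission coefficient $a(z)$ of the Zakharov--Shabat problem, whose zeros in the upper half-plane are the solitons. The main difficulty is that this problem is not self-adjoint. Radiation of finite mass may have zeros arbitrarily close to the real axis, and the potential might lift them to macroscopic height. Three ingredients exclude this.

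First, a lower bound on $|a|$ above height $\eta$ forces the radiation to have amplitude $O(\eta)$ at most times. We prove this from the interaction virial identity of \cite{PV}, the trace formulas of \cite{KT1}, and a translation invariant compactness argument in the spirit of \cite{MV}. The soliton is separated from the radiation by the B\"acklund transformation, as in \cite{MP,KT2}. Second, for radiation of amplitude $O(\eta)$, the drift and variance of $|a|^2$ at height $\eta$ satisfy bounds that are \emph{uniform} as $\eta\to0$. As a consequence, the lower bound on $|a|$ is lost in a kinetic time $s$ with probability $O(s^2)$, uniformly in $\eta$. Third, as long as the lower bound holds at arbitrarily small heights, the radiation obeys \eqref{boltz}, and the maximum principle for that equation restores the bound with a margin. Summing over short time steps closes the argument.

Section \ref{sec:model} contains the assumptions and the general theorem. Section \ref{sec:prelim} collects facts from scattering theory. In Section \ref{sec:long} we show that no solitons are created, and in Section \ref{sec:limit} we prove the theorems. Appendix A contains the diffusion approximation, and Appendix B the computation of the coefficients.

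\subsection{Notation}
\begin{itemize}
\item $\|\cdot\|_p$ is the norm of $L^p(\R)$, $\langle x\rangle=(1+x^2)^{1/2}$, and $\hat w(k)=(2\pi)^{-1/2}\int e^{-ikx}w\,dx$.
\item $\langle f,\varphi\rangle=\int f\varphi\,dk$, and $C_0(\R)$ is the space of continuous functions vanishing at infinity.
\item A prime on a function of $x$ denotes $\partial_x$. Fr\'echet derivatives are written $dF(\psi)[\phi]$. We abbreviate $V(t)=V(\cdot,t)$.
\item $\C_+$ is the open upper half-plane. For $z,\zeta\in\C_+$,
\[
B_\zeta(z)=\frac{z-\zeta}{z-\bar\zeta},\qquad \varphi_z(k)=\frac{-i}{z-k},\qquad \cA_z(w)=\langle|\hat w|^2,\varphi_z\rangle .
\]
We identify $(\nu,v)$ with $\zeta=\frac v2+i\nu$.
\item $\psi^\lambda(t)=\psi(\cdot,t/\lambda^2)$ is the solution in kinetic time.
\end{itemize}

\section{General initial data}\label{sec:model}

\subsection{The model}

We make the following assumptions.

\begin{itemize}
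\item[(A1)] \emph{Regularity.} $V$ is real. The functions $V$, $\partial_xV$ and $\partial_x^2V$ are continuous and bounded by a deterministic constant.
\item[(A2)] \emph{Stationarity.} $V$ is centered and stationary in $(x,t)$, and $R$ is a Schwartz function on $\R^2$.
\item[(A3)] \emph{Finite correlation time.} There is $t_c>0$ such that, for every $t$, the $\sigma$-algebra $\cF_t=\sigma(V(s):s\le t)$ is independent of $\sigma(V(s):s\ge t+t_c)$.
\item[(B)] \emph{Initial data.} $\psi_0\in H^1$, and its inverse transmission coefficient, defined in Section \ref{sec:jost}, has the form
\[
a(z;\psi_0)=B_{\zeta_0}(z)\,b_0(z),\qquad \zeta_0=\tfrac{v_0}2+i\nu_0\in\C_+,\qquad \inf_{\C_+}|b_0|>0 .
\]
\end{itemize}

The value of $t_c$ plays no role, and we take $t_c=1$. Then $R(x,t)=0$ for $|t|\ge1$, and Fourier inversion gives
\begin{equation}\label{inversion}
2\Re\int_0^1\!\!\int e^{i(\omega-\Omega)s}S(q,\omega)\,d\omega\,ds=2\pi S(q,\Omega).
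\end{equation}
Under (B), the Poisson representation of the bounded positive harmonic function $-\log|b_0|$ gives
\begin{equation}\label{f0}
b_0(z)=\exp\langle f_0,\varphi_z\rangle,\qquad 0\le f_0\in L^1\cap L^\infty .
\end{equation}

\begin{remark}
An example of a potential is a smooth compactly supported convolution of $\tanh G$, where $G$ is a continuous centered stationary Gaussian field with compactly supported covariance. For $\psi_0\in H^1\cap L^1$, assumption (B) says that there is one simple eigenvalue and no spectral singularity. It holds for solitons, with $f_0=0$, and for their small perturbations in $H^1\cap L^1$. It also holds for $c\sech x$ with $\frac12<c<\frac32$ \cite{SY}. There is no restriction on the size of $f_0$.
\end{remark}

\begin{remark}\label{rem:coeff}
Since $q^4\le8k^4+8(k-q)^4$, we have
\[
e_{\nu,v}(k,q)\le C\langle q\rangle^{-2}e^{-|k-q|/\nu},\qquad\text{hence}\qquad \Gamma+|\Lambda|+\|E_{\nu,v}\|_\infty\le C\nu .
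\]
The coefficients are smooth, $D$ and $\partial_vD$ are bounded, and $\sqrt D$ is locally Lipschitz because $D\ge0$. The martingale problem for $\cG$ is therefore well posed, and $\nu(t)\ge\nu_0e^{-Ct}$. As $S$ is analytic in $\omega$, we have $\Gamma>0$ unless $S=0$. The operator $\cC$ is a symmetric jump generator with kernel bounded by $C\langle k-k'\rangle^{-2}$. It is bounded on $C_0(\R)$, and $e^{t\cC}$ is a positive contraction on $L^1$ and on $L^\infty$.
\end{remark}

\begin{remark}
For the slowly varying potential $V(hx,ht)$, the coefficients $\Gamma$ and $\Lambda$ are $O(h^\infty)$, and $D/h\to4\pi\int q^2S(q,qv)\,dq$. This is the diffusion coefficient of the classical particle $\dot v=-2\lambda\partial_xV$, in agreement with the particle picture of \cite{AS}.
\end{remark}

\subsection{Statement of the main theorem for general data}

\begin{theorem}\label{th:general}
Assume (A1)--(A3) and (B). Then the conclusions of Theorem \ref{th:main} hold, with the initial value $f_0$ in (iii) given by \eqref{f0}. In addition, with $\zeta^\lambda=v^\lambda/2+i\nu^\lambda$:
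\begin{itemize}
\item[(iv)] For every $\eta>0$, the following event has probability tending to one: for all $t\le T$, the point $\zeta^\lambda(t)$ is a simple zero of $a(\cdot\,;\psi^\lambda(t))$, and there is no other zero in $\{\Im z\ge\eta\}$. For every $z\in\C_+$,
\[
\sup_{t\le T}\Big|a(z;\psi^\lambda(t))-B_{\zeta^\lambda(t)}(z)\exp\langle f^\lambda_t,\varphi_z\rangle\Big|\to0\quad\text{in probability}.
\]
\end{itemize}
\end{theorem}

Theorem \ref{th:main} is the case $f_0=0$.

\section{Mathematical preliminaries}\label{sec:prelim}

\subsection{Hamiltonian structure}

Let $\Phi_t$ be the flow of \eqref{nls} with $\lambda=0$. It conserves
\[
N=\int|\psi|^2,\qquad P=\Im\int\bar\psi\psi',\qquad H=\int|\psi'|^2-|\psi|^4,
\]
and $\|\psi\|_{H^1}^2\le2H+C(N)$. We use the following standard facts \cite{Ca}. Equation \eqref{nls} conserves $N$ and is globally well posed in $H^1$. Since $H^1$ is an algebra, the solution depends smoothly on $(\psi_0,\lambda)$. The derivatives are bounded for bounded times and bounded data, uniformly in the realization of $V$. The map $(t,\psi)\mapsto\Phi_t\psi$ is continuous for the weak topology on bounded subsets of $H^1$. Finally, Strichartz estimates give
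\begin{equation}\label{strichartz}
\int_{-1}^1\|\Phi_t\psi\|_\infty^2\,dt\le C(N(\psi)).
\end{equation}

For a smooth functional $F$ on $H^1$ and a real function $W$, set
\[
g_F(\psi,W)=dF(\psi)[-iW\psi].
\]
If $F$ is conserved by $\Phi_t$, Duhamel's formula shows that solutions of \eqref{nls} satisfy
\begin{equation}\label{Fdot}
\frac d{dt}F(\psi(t))=\lambda\,g_F(\psi(t),V(t)).
\end{equation}

\subsection{Jost solutions and the transmission coefficient}\label{sec:jost}

Let $\psi\in L^2$ and $z\in\C_+$, and write $\eta=\Im z$. The Jost solutions are the column vector $m$ and the row vector $n$ determined by
\begin{equation}\label{ZS}
\begin{aligned}
m_1'&=\bar\psi m_2,& m_2'&=izm_2-\psi m_1,& m(-\infty)&=(1,0)^T,\\
n_1'&=\psi n_2,& n_2'&=-izn_2-\bar\psi n_1,& n(+\infty)&=(1,0).
\end{aligned}
\end{equation}
The product $a(z;\psi)=n(x)m(x)=m_1(+\infty)$ does not depend on $x$. It is analytic in $z$ and conserved by $\Phi_t$. The quantities $a$, $m(x)$ and $n(x)$ are smooth functions of $\psi\in L^2$, with derivatives bounded on bounded sets, uniformly in $x$ and in $\Im z\ge\eta>0$. We refer to \cite{FT,KT1} for these facts. Our spectral parameter is scaled so that the eigenvalue of $Q_\sigma$ is $\zeta=\frac v2+i\nu$, and $a(\cdot\,;Q_\sigma)=B_\zeta$.

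By \eqref{ZS}, $(|m|^2)'=-2\eta|m_2|^2$ and $(|n|^2)'=2\eta|n_2|^2$. The propagator $M(x,y)$ of the system for $m$ is thus a contraction for $x\ge y$, and
\begin{equation}\label{dissip}
|m|,|n|,|a|\le1,\qquad 2\eta\|m_2\|_2^2=2\eta\|n_2\|_2^2=1-|a|^2 .
\end{equation}
Variation of constants gives $|dm(x)[\phi]|,|dn(x)[\phi]|\le\|\phi\|_1$, and
\begin{equation}\label{variation}
da[\phi]=\int(n_1m_2\bar\phi-n_2m_1\phi),\qquad \partial_za=i\int n_2m_2 .
\end{equation}
In particular, $a$ is Lipschitz on $L^2$ with constant $C\eta^{-1/2}$. Since $(n_2m_2)'=-(n_1m_2\bar\psi+n_2m_1\psi)$,
\begin{equation}\label{ga}
g_a(\psi,W)=i\int W(n_1m_2\bar\psi+n_2m_1\psi)=i\int W'n_2m_2 .
\end{equation}
We have $a-1=\int\bar\psi m_2$ and $\hat m_2=\varphi_z\widehat{\psi m_1}$. It follows that $|a-1|\le C_\eta/|z|$ on $\{\Im z\ge\eta\}$, uniformly on bounded subsets of $H^1$.

The harmonic function $\Re(1-a)$ is nonnegative, and $y\Re(1-a(iy))\to N(\psi)$ as $y\to\infty$. Its Poisson representation gives, for all $\psi\in L^2$,
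\begin{equation}\label{planch}
\int\big(1-|a(k+i\eta)|^2\big)dk\le2\int\Re\big(1-a(k+i\eta)\big)dk=2\pi N(\psi).
\end{equation}

We use the trace formulas in the following form \cite[Section 2]{KT1}. For $\psi\in H^1$ there is a positive measure $\Sigma$ on $\C$ such that
\begin{equation}\label{trace}
N=\Sigma(\C),\qquad H=\int\Re(p^2)\,d\Sigma(p),\qquad -\log|a(z)|=\int\Re\frac i{z-p}\,d\Sigma(p),
\end{equation}
the last identity holding when $z$ lies higher than all zeros of $a$. The measure $\Sigma$ is the sum of a measure on $\R$ and of arc length on the segments $[\bar z_j,z_j]$, where $z_j$ runs over the zeros of $a$ with multiplicity.

\begin{lemma}\label{lm:factor}
(a) If $u_j\to U$ weakly in $H^1$, then $\limsup|a(z;u_j)|\le|a(z;U)|$.

(b) Let $U_j$ lie in a compact subset of $L^2$, and let $w_j$ be bounded in $L^2$ with $\|w_j\|_\infty\to0$. Then, locally uniformly in $z\in\C_+$,
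\[
a(z;U_j+w_j)-a(z;U_j)\,e^{\cA_z(w_j)}\to0 .
\]
\end{lemma}

\begin{proof}
(a) We have $a=n(r)M(r,-r)m(-r)$ and $M_{11}(r,-r)=a(z;u\mathbf 1_{[-r,r]})$. Hence
\[
|a(z;u)|\le|a(z;u\mathbf 1_{[-r,r]})|+|m_2(-r)|+|n_2(r)| .
\]
Average over $r\in[\ell,2\ell]$. By \eqref{dissip}, the last two terms contribute $O((\eta\ell)^{-1/2})$. Take $u=u_j$, let $j\to\infty$, and then let $\ell\to\infty$.

(b) Let $\ell=\ell_j\to\infty$ with $\ell\|w_j\|_\infty^2\to0$. At the cost of $o(1)$ in $L^2$, we may suppose that $U_j$ is supported in $[-\ell,\ell]$ and that $w_j$ vanishes on $[-2\ell,2\ell]$. Write $w_j=w^-+w^+$ for the left and right parts. Across each of the two gaps the propagator is $\operatorname{diag}(1,e^{iz\ell})$, so
\[
a(U_j+w_j)=a(w^-)\,a(U_j)\,a(w^+)+o(1).
\]
Since $\cA_z(w)=-\iint_{x>y}\bar w(x)e^{iz(x-y)}w(y)$, we also have $\cA_z(w_j)=\cA_z(w^-)+\cA_z(w^+)+o(1)$. Finally, for a potential $w$ with $\|w\|_\infty\le\eta/4$, the ratio $\chi=m_2/m_1$ satisfies
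\[
\chi(x)=-\int_{-\infty}^xe^{iz(x-y)}(w+\bar w\chi^2)(y)\,dy .
\]
This gives $\|\chi\|_p\le2\|w\|_p/\eta$ for $p=2,\infty$. Therefore
\[
\log a(w)=\int\bar w\chi=\cA_z(w)+O(\eta^{-3}\|w\|_\infty^2\|w\|_2^2).\qedhere
\]
\end{proof}

\subsection{Position and removal of a soliton}

Suppose that $\psi\in H^1$ and that $\zeta=\frac v2+i\nu$ is a simple zero of $a$. At $z=\zeta$, the vector $m$ is a constant multiple of $e^{i\zeta x}(-n_2,n_1)^T$. There is thus a real number $X(\psi)$ such that
\begin{equation}\label{X}
|m(x,\zeta)|=|n(x,\zeta)|\,e^{-\nu(x-X)} .
\end{equation}
The evolution of the norming constant gives $X(\Phi_t\psi)=X(\psi)+vt$.

Let $\chi=m_2/m_1$ at $z=\zeta$, and let $\Pi(x)$ be the orthogonal projection onto $m(x,\zeta)^\perp$. The B\"acklund transformation which removes the soliton is
\begin{equation}\label{backlund}
u=\cD\psi=\psi+\frac{2\nu\chi}{1+|\chi|^2}\in H^1 .
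\end{equation}
It commutes with $\Phi_t$. With $B=B_\zeta(z)$, it satisfies
\begin{equation}\label{dressing}
m(\psi)=\big(1+(B-1)\Pi\big)m(u),\qquad n(\psi)=n(u)\big(B+(1-B)\Pi\big),\qquad a(\psi)=B\,a(u);
\end{equation}
see \cite{KT2}. By \eqref{trace}, $N(u)=N(\psi)-2\nu$ and $H(u)=H(\psi)-\frac12\nu v^2+\frac23\nu^3$.

\begin{lemma}\label{lm:backlund}
If $\|u\|_\infty\le\nu/4$, there is a soliton $Q_\sigma$ with eigenvalue $\zeta$ such that
\[
\|\psi-Q_\sigma\|_\infty\le5\|u\|_\infty,\qquad \nu|y-X(\psi)|\le1+8\|u\|_2^2/\nu .
\]
\end{lemma}

\begin{proof}
By \eqref{ZS} and \eqref{backlund},
\[
\chi'=i\bar\zeta\chi-u-\bar u\chi^2 .
\]
Also $\chi(-\infty)=0$ and $\chi(+\infty)=\infty$. Wherever $|\chi|=1$ we have $|\chi|'\ge\nu-2|u|>0$. Hence there is a unique $y$ with $|\chi(y)|=1$, and $|\chi|<1$ precisely to its left. Let $\chi_0(x)=\chi(y)e^{i\bar\zeta(x-y)}$. Integrating the equation for $\chi$ to the left of $y$, and the equation for $1/\chi$ to the right, gives
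\[
\|\chi-\chi_0\|_{L^p(-\infty,y)}\le\frac{2\|u\|_p}\nu,\qquad
\|\chi^{-1}-\chi_0^{-1}\|_{L^p(y,\infty)}\le\frac{2\|u\|_p}\nu\qquad(p=2,\infty).
\]
The function $Q_\sigma=-2\nu\chi_0/(1+|\chi_0|^2)$ is a soliton centered at $y$. The expression $\chi/(1+|\chi|^2)$ is $1$-Lipschitz both in $\chi$ and in $1/\chi$, which proves the first bound. Next,
\[
0\le-\log|m(y)|=\nu\int_{-\infty}^y\frac{|\chi|^2}{1+|\chi|^2}\le1+\frac{8\|u\|_2^2}\nu ,
\]
and the same inequalities hold for $-\log|n(y)|$. The second bound follows from \eqref{X}.
\end{proof}

\section{Long-time dynamics in a random potential}\label{sec:long}

Fix $T>0$ and $\delta\in(0,1)$ with $\nu_0>\delta$ and $H(\psi_0)<1/\delta$. Put $N_0=N(\psi_0)$ and
\[
K=2+\pi\|f_0\|_\infty+\pi T\sup_{\nu\le N_0,\ v\in\R}\|E_{\nu,v}\|_\infty,\qquad A=20K,\qquad \eta_0=\frac\delta{4A}.
\]
For $0<\eta\le\eta_0$, let $\cK_\eta$ be the set of $\psi\in H^1$ with $N(\psi)\le N_0$ such that $a(\cdot\,;\psi)=B_\zeta b$, where $b$ is analytic and
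\begin{equation}\label{three}
H(\psi)\le1/\delta,\qquad \Im\zeta\ge\delta,\qquad \inf_{\Im z\ge\eta}|b(z)|\ge e^{-K}.
\end{equation}
These sets are bounded in $H^1$ and invariant under translations and $\Phi_t$. They shrink as $\eta$ decreases. On $\cK_{\eta_0}$ the eigenvalue $\zeta$ stays in a compact subset of $\C_+$, and $|b|=|a(\cdot\,;\cD\psi)|\le1$.

Let $\tau_\eta$ be the first time at which one of the inequalities \eqref{three} becomes an equality for $\psi^\lambda(t)$, or $T$ if this does not happen before $T$. Let $\cN_\eta$ be the event that the third inequality is an equality at time $\tau_\eta$. The aim of this section is the following proposition, which excludes the creation of solitons.

\begin{proposition}\label{pr:main}
For every $\eta\in(0,\eta_0]$, $\Pb(\cN_\eta)\to0$ as $\lambda\to0$.
\end{proposition}

In this section, constants $C$ may depend on $T$, $\delta$, $\psi_0$ and the law of $V$, but not on $\eta$ or $\lambda$. Terms $O(\lambda)$, and terms $o(1)$ as $\lambda\to0$, may depend on $\eta$. They are uniform in the realization.

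\subsection{The effective generator}

Let $\cK\subset H^1$ be bounded and invariant under $\Phi_t$. We call a functional $F$ \emph{admissible} on $\cK$ if, on a neighbourhood of $\cK$ of uniform size, it is conserved by $\Phi_t$ and bounded together with its first three derivatives. The functionals $H$ and $a(z)$ are admissible. By Rouch\'e's theorem and Cauchy's formula, $\zeta$ and $\log b(z)$, $\Im z\ge\eta$, are admissible on $\cK_\eta$. The logarithm is normalized to vanish at infinity.

The position $X$ has a bounded derivative near $\cK_{\eta_0}$. To see this, translate so that $X(\psi)=0$, and let $c=|m(0,\zeta)|=|n(0,\zeta)|$. By \eqref{X} and the monotonicity of $|m|$ and $|n|$, we have $|m||n|\le\min(c,e^{-\nu|x|})$. Thus \eqref{variation} gives $e^{-K}/2\nu\le|\partial_za(\zeta)|\le4\sqrt c/\nu$, and $c$ is bounded below. The formula $X=\nu^{-1}\log(|m(0,\zeta)|/|n(0,\zeta)|)$ proves the claim. As in \eqref{Fdot}, it follows that
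\begin{equation}\label{position}
\lambda^2X(\psi^\lambda(t))=\int_0^tv(\psi^\lambda(s))\,ds+O(\lambda),\qquad t\le\tau_\eta .
\end{equation}

For a real function $W$, let
\[
\phi_s[W]=d\Phi_s(\Phi_{-s}\psi)[-iW\Phi_{-s}\psi]
\]
be the response at $\psi$ to a kick by $W$ given $s$ units of time earlier. Define
\begin{equation}\label{L}
\cL F(\psi)=\int_0^1\E\,d_\psi g_F(\psi,V(0))\big[\phi_s[V(-s)]\big]\,ds,\qquad
\cV F(\psi)=\E|g_F(\psi,V(0))|^2 .
\end{equation}
Both are bounded and Lipschitz on $\cK$ when $F$ is admissible. If $g_F(\psi,W)=\int Wh$, then $\cV F\le C\|h\|_2^2$. For a conserved functional $G$ we have $dG[\phi_s[W]]=g_G(\Phi_{-s}\psi,W)$. Hence $\cL$ obeys the chain rule of a second order operator, and
\begin{equation}\label{product}
\begin{gathered}
\cL(FG)=F\cL G+G\cL F+2[F,G],\\
2[F,G]=\int_0^1\E\big(g_F(\psi,V(0))\,g_G(\Phi_{-s}\psi,V(-s))+(F\leftrightarrow G)\big)\,ds .
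\end{gathered}
\end{equation}

The next lemma is a diffusion approximation of the classical type \cite{Kh}. It is proved in Appendix A.

\begin{lemma}\label{lm:diff}
Let $F$ be admissible on $\cK$. Let $\tau\le T$ be a stopping time for $(\cF_{t/\lambda^2})$ such that $\psi^\lambda(t)\in\cK$ for $t\le\tau$. Then
\[
F(\psi^\lambda(t\wedge\tau))=F(\psi_0)+\int_0^{t\wedge\tau}\cL F(\psi^\lambda(s))\,ds+Z_t+O(\lambda),\qquad t\le T.
\]
For $0\le t_0<t_1\le T$, the process $Z$ satisfies $\E[Z_{t_1}-Z_{t_0}\mid\cF_{t_0/\lambda^2}]=O(\lambda)$ and
\[
\E\sup_{t_0\le t\le t_1}|Z_t-Z_{t_0}|^4\le C_0\,\E\Big(\int_{t_0\wedge\tau}^{t_1\wedge\tau}\cV F(\psi^\lambda(s))\,ds\Big)^2+O(\lambda).
\]
Here $C_0$ is an absolute constant. The terms $O(\lambda)$ depend on $F$ only through the bounds in the definition of admissibility.
\end{lemma}

\subsection{Control of the radiation}

We say that $u\in H^1$ is \emph{$\eta$-dispersed} if, for all $|s|\le1$,
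\[
\|\Phi_su\|_\infty\le A\eta\qquad\text{and}\qquad \sup_x\int_x^{x+\eta^{-2}}|\Phi_su|^2\le A\eta .
\]

\begin{lemma}\label{lm:disperse}
Let $\cS$ be the set of $u\in H^1$ with $N(u)\le N_0$, $H(u)\le H_0$ and $|a(z;u)|\ge e^{-K}$ for $\Im z\ge\eta$. Then
\[
\lim_{L\to\infty}\ \sup_{u\in\cS}\ \frac1L\,\big|\{t\in[0,L]:\Phi_tu\text{ is not $\eta$-dispersed}\}\big|=0 .
\]
\end{lemma}

\begin{proof}
Let $u_j\in\cS$ and $L_j\to\infty$. It suffices to show that the fraction of bad times tends to zero along a subsequence.

\emph{Step 1: an invariant measure.} Let $\cX$ be the weak closure of $\cS$ in $H^1$. It is compact and metrizable, and its topology is that of locally uniform convergence. Translations and $\Phi_t$ act on it by homeomorphisms that fix $0$. By Lemma \ref{lm:factor}(a), every $U\in\cX$ satisfies $|a(z;U)|\ge e^{-K}$ for $\Im z\ge\eta$. On $\cX\setminus\{0\}$ consider the measures
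\[
\mu_j=\frac1{L_j}\int_0^{L_j}\!\!\int_\R\delta_{(\Phi_tu_j)(x+\cdot)}\,dx\,dt .
\]
They satisfy $\int|U(y)|^2d\mu_j\le N_0$ for every $y$, so they are uniformly bounded on compact subsets of $\cX\setminus\{0\}$. A subsequence converges vaguely to a measure $\mu$ which is invariant under translations and under $\Phi_t$. The measure $\tilde\mu=|U(0)|^2\mu$ is finite.

Let $G$ be a bounded Borel function that is invariant under translations. Insert the factor $1=N(U)^{-1}\int|\Phi_{-s}U(x)|^2dx$, and translate by $-x$. This gives
\begin{equation}\label{transport}
\int G\,d\tilde\mu=\int G(U)\,|\Phi_{-s}U(0)|^2\,d\mu=\int G\circ\Phi_s\,d\tilde\mu .
\end{equation}

\emph{Step 2: the virial identity.} Let $p=\Im(\bar UU')$. Along the flow,
\[
\partial_t|U|^2=-2p',\qquad \partial_tp=\big(\tfrac12(|U|^2)''-2|U'|^2+|U|^4\big)'.
\]
With $\vartheta(x)=r\tanh(x/r)$, the functional $I_r(U)=\iint\vartheta(x-y)p(x)|U(y)|^2$ is bounded on $\cX$ and invariant under translations. Its time derivative is
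\begin{align*}
&\iint\vartheta'(x-y)\Big[\big(2|U'|^2-|U|^4\big)(x)\,|U(y)|^2-2p(x)p(y)\Big]\\
&\qquad-\frac12\iint\vartheta'''(x-y)|U(x)|^2|U(y)|^2 .
\end{align*}
As $r\to\infty$, this converges boundedly to $2(NH-P^2)+N\|U\|_4^4$. Apply \eqref{transport} with $s=1$ to $G=I_r\mathbf 1_{\{NH\ge P^2\}}$, and let $r\to\infty$. The limiting integrand is strictly positive on $\{NH\ge P^2\}$, so this set is $\tilde\mu$-null. Being invariant under translations, it is also $\mu$-null. Thus $NH<P^2$ for $\mu$-almost every $U$.

\emph{Step 3: such states are small.} Let $U\in\cX$ satisfy $NH<P^2$. A Galilean boost translates $a$ horizontally and does not affect the norms to be estimated. We may therefore assume that $P=0$ and $H<0$. The measure $\Sigma$ in \eqref{trace} is supported in $\{|\Im p|\le\eta\}$, so
\[
\int(\Re p)^2d\Sigma\le\int(\Im p)^2d\Sigma\le\eta^2N .
\]
At least three quarters of its mass lies in $\{|\Re p|\le2\eta\}$. There $\Re\frac i{2i\eta-p}\ge\frac1{13\eta}$, and the same expression is positive on the rest of the support. Hence $K\ge-\log|a(2i\eta)|\ge3N/(52\eta)$, and $N\le18K\eta$. Moreover, $H<0$ gives $\|U'\|_2\le\|U\|_\infty N^{1/2}$. Together with $\|U\|_\infty^2\le N^{1/2}\|U'\|_2$, this yields $\|U\|_\infty\le N$. The same bounds hold for every $\Phi_sU$.

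\emph{Step 4: conclusion.} Let $\mathcal O$ be the set of $U\in\cX$ such that, for some $|s|\le1$,
\[
|\Phi_sU(0)|\ge19K\eta\qquad\text{or}\qquad\int_0^{\eta^{-2}}|\Phi_sU|^2\ge19K\eta .
\]
It is a compact subset of $\cX\setminus\{0\}$, and $\mu(\mathcal O)=0$ by Steps 2 and 3. Thus $\mu_j(\mathcal O)\to0$. If $\Phi_tu_j$ is not $\eta$-dispersed, the $H^1$ bound shows that $(\Phi_tu_j)(x+\cdot)\in\mathcal O$ for all $x$ in an interval of some fixed length $c_\eta>0$. The fraction of such times is at most $\mu_j(\mathcal O)/c_\eta$.
\end{proof}

We call $\psi\in\cK_\eta$ \emph{resolved} if $\cD\psi$ is $\eta$-dispersed. By Lemma \ref{lm:backlund}, a resolved state satisfies
\begin{equation}\label{resolved}
\Phi_s\psi=Q_s+w_s,\qquad\|w_s\|_\infty\le5A\eta,\qquad|s|\le1,
\end{equation}
where $Q_s$ is a soliton with eigenvalue $\zeta(\psi)$. The center of $Q_0$ is within a constant $C_*$ of $X(\psi)$.

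\begin{lemma}\label{lm:average}
Let $G\ge0$ be bounded and Lipschitz on $\cK_\eta$, and let $G\le G_0$ on resolved states. Then, uniformly in $0\le t_0\le t_1\le\tau_\eta$,
\[
\int_{t_0}^{t_1}G(\psi^\lambda(t))\,dt\le(t_1-t_0)G_0+o(1).
\]
\end{lemma}

\begin{proof}
Cut $[t_0,t_1]$ into intervals of length $\lambda^2L$. On each of them, the solution is within $C_L\lambda$ in $H^1$ of an orbit of $\Phi_t$ that lies in $\cK_\eta$. The map $\cD$ sends this orbit to an orbit in the set $\cS$ of Lemma \ref{lm:disperse}, for a suitable $H_0$. Let $\lambda\to0$ and then $L\to\infty$.
\end{proof}

\subsection{Uniform estimates near the real axis}

Let $Y_k(\psi)=|a(k+i\eta;\psi)|^2$. The point of the next lemma is that its constant does not depend on $\eta$.

\begin{lemma}\label{lm:uniform}
We have $\cV Y_k\le C$ on $\cK_\eta$. On resolved states,
\[
\sup_k|\cL Y_k|\le C\qquad\text{and}\qquad\int\cV Y_k\,dk\le C\eta .
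\]
\end{lemma}

\begin{proof}
Throughout, $z=k+i\eta$. By \eqref{ga}, $g_a=\int Wh$ with $|h|\le|\psi|$. Hence $\cV a$, $\cV Y_k$ and $|[a,\bar a]|$ are bounded by $C$. From now on $\psi$ is resolved.

\emph{Step 1: the variance.} Let $\beta=m_1\bar n_2-m_2\bar n_1$, so that $|\beta|^2=|m|^2|n|^2-|a|^2$. By \eqref{ga},
\[
g_{Y_k}=-2\int W\,\Im\big[\bar\psi\,(\bar an_1m_2-a\bar n_2\bar m_1)\big].
\]
Substituting $a=n_1m_1+n_2m_2$, we find
\[
\bar an_1m_2-a\bar n_2\bar m_1=-n_1\bar m_1\beta-m_2\bar n_2\bar\beta .
\]
Therefore $\cV Y_k\le C\int|\psi|^2|\beta|^2dx$, and it suffices to prove that $\sup_x\int|\beta|^2dk\le C\eta$.

Let $u=\cD\psi$. The two matrices in \eqref{dressing} are contractions, so
\[
|\beta(\psi)|^2\le|\beta(u)|^2+1-|B_\zeta|^2 .
\]
An explicit integration gives $\int(1-|B_\zeta(k+i\eta)|^2)\,dk\le4\pi\eta$. For the potential $u$, we have $|\beta|\le|m_2|+|n_2|$. For $y<x$,
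\[
|m_2(x)|\le|M_{21}(x,y)|+|m_2(y)|,\qquad |M_{21}(x,y)|^2\le1-|a(z;u\mathbf 1_{[y,x]})|^2 .
\]
Average over $y\in[x-\eta^{-2},x]$ and integrate in $k$. By \eqref{dissip} and \eqref{planch},
\[
\int|m_2(x)|^2dk\le4\pi\int_{x-\eta^{-2}}^x|u|^2+2\eta^2\cdot\frac{\pi N_0}\eta\le C\eta .
\]
The estimate for $n_2$ is the same.

\emph{Step 2: localization of the response.} By \eqref{product} it remains to bound $\Re(\bar a\,\cL a)$. We have $\E[V(x,0)V(\cdot,-s)]=R(x-\cdot,s)$. Put $\phi^{x,s}=\phi_s[R(x-\cdot,s)]$. Then \eqref{ga} and \eqref{L} give
\begin{equation}\label{La}
\cL a=i\int_0^1\!\!\int d\big(n_1m_2\bar\psi+n_2m_1\psi\big)(x)\big[\phi^{x,s}\big]\,dx\,ds .
\end{equation}
Fix $x$ and $s$. The function $\phi^{x,s}$ is the value at $t=0$ of the solution $\phi(t)$ of the linearized equation with $\phi(-s)=-iR(x-\cdot,s)\Phi_{-s}\psi$. The $H^1$ norm of $\phi(t)$ grows at a bounded rate, and
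\[
\frac d{dt}\|(\cdot-x)\phi\|_2\le2\|\phi'\|_2+C\|(\cdot-x)\phi\|_2 .
\]
Consequently, for $-s\le t\le0$,
\begin{equation}\label{weighted}
\|\phi(t)\|_1\le C\|\langle\cdot-x\rangle\phi(t)\|_2\le C\alpha(x),
\end{equation}
where
\[
\alpha(x)^2=\int\frac{|\Phi_{-s}\psi|^2+|(\Phi_{-s}\psi)'|^2}{\langle x-y\rangle^2}\,dy,\qquad\|\alpha\|_2\le C .
\]
The terms of \eqref{La} in which the derivative falls on $m$ or $n$ are bounded by $C\int|\psi|\alpha\le C$. Writing $\Theta_s(x)=\phi^{x,s}(x)$, we obtain
\begin{equation}\label{La2}
\cL a=i\int_0^1\!\!\int\big(n_1m_2\bar\Theta_s+n_2m_1\Theta_s\big)\,dx\,ds+O(1).
\end{equation}

\emph{Step 3: comparison with the free flow.} Write $R(x,s)=\int e^{iqx}\tilde R(q,s)\,dq$, and set
\[
\kappa_s(p)=\int\tilde R(q,s)\,e^{is(2pq-q^2)}\,dq .
\]
This function is bounded and Lipschitz in $p$, uniformly in $s\in[0,1]$. We use the same symbol for the Fourier multiplier $\kappa_s(-i\partial_x)$. Testing on plane waves shows that
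\[
\big[e^{is\partial_x^2}R(x-\cdot,s)e^{-is\partial_x^2}h\big](x)=(\kappa_sh)(x).
\]
We claim that
\begin{equation}\label{split}
\Theta_s=-i\kappa_s\psi+\Theta^{(1)}+\Theta^{(2)},\qquad\|\Theta^{(1)}\|_1\le C,\qquad\|\Theta^{(2)}\|_2\le C\eta .
\end{equation}
Duhamel's formula for $\phi$ and the $L^1$--$L^\infty$ dispersive estimate give
\[
\big|\Theta_s(x)+i(\kappa_se^{is\partial_x^2}\Phi_{-s}\psi)(x)\big|\le C\int_{-s}^0|t|^{-1/2}\,\big\||\Phi_t\psi|^2\phi(t)\big\|_1\,dt .
\]
By \eqref{resolved} and \eqref{weighted}, the norm on the right is at most $C(\eta^2+\langle x-y_t\rangle^{-1})\alpha(x)$, where $y_t$ is the center of $Q_t$. This error has the form required in \eqref{split}. Next,
\[
\psi-e^{is\partial_x^2}\Phi_{-s}\psi=2i\int_{-s}^0e^{-it\partial_x^2}\big(|\Phi_t\psi|^2\Phi_t\psi\big)\,dt .
\]
The cubic term equals $|Q_t|^2Q_t$ up to $C\eta$ in $L^2$. The function $\kappa_se^{-it\partial_x^2}(|Q_t|^2Q_t)$ is bounded in $L^2(\langle x-y_t\rangle^2dx)$, hence in $L^1$. This proves \eqref{split}.

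By \eqref{dissip}, the terms $\Theta^{(1)}$ and $\Theta^{(2)}$ contribute at most $C+C\eta^{1/2}$ to \eqref{La2}. We may also replace the multiplier $\kappa_s$ by the constant $\kappa_s(k)$. Indeed, $\kappa_s(p)-\kappa_s(k)$ is $p-k$ times a bounded function, and \eqref{ZS} gives
\begin{align*}
(\partial_x-ik)(n_1m_2)&=-\eta\,n_1m_2+\psi\,(n_2m_2-n_1m_1),\\
(\partial_x+ik)(n_2m_1)&=\eta\,n_2m_1+\bar\psi\,(n_2m_2-n_1m_1).
\end{align*}
The right-hand sides are bounded in $L^2$, so the replacement costs $O(1)$ by Plancherel's theorem. Finally, $\int(n_2m_2)'=0$ gives $-\int n_2m_1\psi=\int n_1m_2\bar\psi=\int n_1m_1'$. Altogether,
\begin{equation}\label{La3}
\cL a=-\Big(2\Re\int_0^1\kappa_s(k)\,ds\Big)\int n_1m_1'\,dx+O(1).
\end{equation}

\emph{Step 4: a cancellation.} The coefficient in \eqref{La3} is real and bounded. Inserting $\bar a=\bar n_1\bar m_1+\bar n_2\bar m_2$ under the integral, we get
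\[
\Re\,\bar a\int n_1m_1'=\frac12\int|n_1|^2(|m_1|^2)'+\Re\int n_1\bar n_2\bar\psi\,|m_2|^2 .
\]
In the first term use $(|m_1|^2)'=-2\eta|m_2|^2-(|m_2|^2)'$. Integrate the last summand by parts, noting that $|(|n_1|^2)'|\le2|\psi|$. By \eqref{dissip} and \eqref{resolved},
\[
\Big|\Re\,\bar a\int n_1m_1'\Big|\le\frac12+2\int|\psi||m_2|^2\le\frac12+2\|Q_0\|_1+\frac{\|w_0\|_\infty}\eta\le C .\qedhere
\]
\end{proof}

\subsection{Equations of motion for the scattering data}

For $\psi\in\cK_{\eta_0}$, let $\dd(\psi)$ be the minimum of $\|\psi-Q_\sigma\|_\infty$ over the solitons with eigenvalue $\zeta(\psi)$ and $|y-X(\psi)|\le C_*$. Choose a minimizer $\sigma(\psi)$ measurably, and put $w=\psi-Q_{\sigma(\psi)}$. The function $\dd$ is bounded and Lipschitz, and $\dd\le5A\eta$ on resolved states.

\begin{lemma}\label{lm:limit}
Fix $z\in\C_+$, $\eta_1<\min(\eta_0,\Im z)$ and $G\in C_c^\infty(\C_+)$. As $\dd(\psi)\to0$ with $\psi\in\cK_{\eta_1}$, the following quantities tend to zero uniformly:
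\begin{gather*}
\cL(G\circ\zeta)-(\cG G)(\zeta),\qquad \log b(z)-\cA_z(w),\qquad \cV\log b(z),\\
\cL\log b(z)-\langle|\hat w|^2,\cC\varphi_z\rangle-\langle E_{\nu,v},\varphi_z\rangle .
\end{gather*}
\end{lemma}

\begin{proof}
Define a map $\Psi=\Psi_{\eps,\eps'}$ as follows: apply $\Phi_{-1}$, solve \eqref{nls} with coupling $\eps$ from time $-1$ to time $0$, and multiply by $e^{-i\eps'V(0)}$. At $\eps=\eps'=0$ we have
\[
\cL F=\E\,\partial_\eps\partial_{\eps'}F(\Psi\psi),\qquad g_F(\psi,V(0))=\partial_{\eps'}F(\Psi\psi).
\]
Let $\Psi^0$ be the same map for the linear equation. Write $\psi=Q+w$ as above, and translate so that $Q$ is centered at the origin. In this proof, $o(1)$ refers to $\|w\|_\infty\to0$ and is uniform in the realization of $V$ and in small $\eps,\eps'$.

For solutions bounded in $H^1$, linear or nonlinear, the mass weighted by a smooth cutoff at scale $\ell$ changes by $O(1/\ell)$ in unit time. Taking $\ell=1/\|w\|_\infty$ and using the $H^1$ bound, we see that the linear evolution of $w$ stays $o(1)$ in $L^\infty$. The same estimate shows that $\Psi Q$ stays in a compact subset of $L^2$. The sum of the nonlinear evolution of $Q$ and the linear evolution of $w$ solves the nonlinear equation up to $o(1)$ in $L^2$. Gronwall's lemma gives
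\[
\Psi\psi=\Psi Q+\Psi^0w+o(1)\quad\text{in }L^2 .
\]
By Lemma \ref{lm:factor}(b) and the argument principle,
\[
\zeta(\Psi\psi)=\zeta(\Psi Q)+o(1),\qquad \log b(z;\Psi\psi)=\log b(z;\Psi Q)+\cA_z(\Psi^0w)+o(1).
\]
All terms have bounded third derivatives in $(\eps,\eps')$. By interpolation, these relations may be differentiated twice.

The soliton terms are computed in Appendix B. At $Q$ we have
\begin{equation}\label{atQ}
\cL(G\circ\zeta)=\cG G,\qquad \log b(z)=0,\qquad d\log b(z)=0,\qquad\cL\log b(z)=\langle E_{\nu,v},\varphi_z\rangle .
\end{equation}
For the linear term, $\partial_{\eps'}\cA_z(\Psi^0w)=\int V(0)h$, where $\|h\|_2\le C_z\|w\|_\infty\|w\|_2=o(1)$. Also, $\E\,\partial_\eps\partial_{\eps'}\cA_z(\Psi^0w)$ is the quadratic form, evaluated at $w$, of the double commutator
\[
-\int_0^1\E\Big[e^{is\partial_x^2}V(-s)e^{-is\partial_x^2},\big[V(0),\varphi_z(-i\partial_x)\big]\Big]\,ds .
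\]
By stationarity this is a Fourier multiplier, and by \eqref{inversion} its symbol is $\cC\varphi_z$.
\end{proof}

We call a random variable depending on $\eta$ and $\lambda$ \emph{negligible} if the expectation of its modulus tends to zero when first $\lambda\to0$ and then $\eta\to0$. For $t\le\tau_\eta$, let $f^\lambda_t$ solve \eqref{boltz} along the path $\zeta(\psi^\lambda(t))$, with initial value $f_0$. By Remark \ref{rem:coeff} and the choice of $K$,
\begin{equation}\label{maxprinciple}
0\le\pi f_t^\lambda\le K-2,\qquad\text{so that}\qquad|\exp\langle f^\lambda_t,\varphi_z\rangle|\ge e^{2-K}\ \text{ on }\C_+ .
\end{equation}

\begin{lemma}\label{lm:kinetic}
For $z\in\C_+$ and $\varphi\in C_0(\R)$, the following are negligible:
\begin{gather*}
\int_0^{\tau_\eta}\dd(\psi^\lambda(t))\,dt,\qquad
\int_0^{\tau_\eta}\big|\langle|\hat w|^2-f^\lambda_t,\varphi\rangle\big|\,dt,\\
\sup_{t\le\tau_\eta}\big|\log b(z;\psi^\lambda(t))-\langle f^\lambda_t,\varphi_z\rangle\big| .
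\end{gather*}
\end{lemma}

\begin{proof}
The first statement follows from Lemma \ref{lm:average}. Each of the bounded quantities in Lemma \ref{lm:limit} therefore has a negligible integral, in modulus, over $[0,\tau_\eta]$.

Put $f^\sharp_t(k)=-\frac1\pi\log|b(k+i\eta;\psi^\lambda(t))|\ge0$. By the Poisson representation, $\int f_t^\sharp\le N_0$ and
\[
\langle f^\sharp_t,\varphi_z\rangle=\log b(z+i\eta)=\log b(z)+O_z(\eta).
\]
The functions $\varphi_z$ and $\bar\varphi_z$ span a dense subspace of $C_0(\R)$. Hence $\int_0^{\tau_\eta}|\langle f^\sharp_t-|\hat w|^2,\varphi\rangle|\,dt$ is negligible for every $\varphi\in C_0(\R)$. Define
\[
r_t(\varphi)=\langle f^\sharp_t-f_0,\varphi\rangle-\int_0^t\big(\langle f_s^\sharp,\cC\varphi\rangle+\langle E_{\nu(s),v(s)},\varphi\rangle\big)\,ds .
\]
Lemma \ref{lm:diff} with $F=\log b(z)$, together with Lemma \ref{lm:limit}, shows that $\sup_{t\le\tau_\eta}|r_t(\varphi)|$ is negligible for $\varphi=\varphi_z$. Since $|r_t(\varphi)|\le C\|\varphi\|_\infty$, this extends to all $\varphi$, uniformly on compact subsets of $C_0(\R)$. By Duhamel's formula,
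\[
\langle f^\sharp_t-f^\lambda_t,\varphi\rangle=r_t(\varphi)+\int_0^tr_s\big(\cC e^{(t-s)\cC}\varphi\big)\,ds .
\]
The supremum of the left-hand side over $t\le\tau_\eta$ is therefore negligible. The two remaining statements follow.
\end{proof}

\subsection{Proof of Proposition \ref{pr:main}}

Write $b_t=b(\cdot\,;\psi^\lambda(t))$. For $0\le t<t+s\le T$, consider the event
\[
\mathcal E=\cN_\eta\cap\{t<\tau_\eta\le t+s\}\cap\Big\{\inf_{\Im z\ge\eta}|b_t(z)|\ge e^{1-K}\Big\}.
\]
We first show that there are $s_0>0$ and $C$, \emph{independent of $\eta$}, such that
\begin{equation}\label{step}
\limsup_{\lambda\to0}\Pb(\mathcal E)\le Cs^2\qquad\text{for }s\le s_0 .
\end{equation}

Choose $k_\eta$ such that $Y_k>\frac12$ on $\cK_\eta$ for $|k|\ge k_\eta-1$. On $\mathcal E$, the minimum principle provides a real $k_0$ with $|b_{\tau_\eta}(k_0+i\eta)|=e^{-K}$, and $|k_0|<k_\eta-1$. On the line $\Im z=\eta$ we have $e^{-1}\le|B_\zeta|^2\le1$. With $c=\frac12e^{-2K}$, it follows that
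\[
Y_{k_0}(\psi^\lambda(t))-Y_{k_0}(\psi^\lambda(\tau_\eta))\ge2c .
\]
Cauchy's estimate gives $|\partial_kY_k|\le2/\eta$. The same difference is therefore at least $c$ for $|k-k_0|\le c\eta/4$.

Let $Z^k$ be the process of Lemma \ref{lm:diff} for $F=Y_k$ and $\tau=\tau_\eta$. By Lemmas \ref{lm:average} and \ref{lm:uniform}, the drift of $Y_k$ between $t$ and $\tau_\eta$ is at most $Cs+o(1)$, uniformly in $|k|\le k_\eta$. Choose $s_0$ with $Cs_0\le c/3$. For small $\lambda$, on $\mathcal E$ we then have $|Z^k_{t+s}-Z^k_t|\ge c/2$ on an interval of values of $k$ of length $c\eta/2$. Lemmas \ref{lm:diff}, \ref{lm:average} and \ref{lm:uniform} give
\begin{align*}
\frac{c^5\eta}{32}\,\Pb(\mathcal E)&\le\int_{-k_\eta}^{k_\eta}\E|Z^k_{t+s}-Z^k_t|^4\,dk\\
&\le Cs\,\E\int_{t\wedge\tau_\eta}^{(t+s)\wedge\tau_\eta}\!\int_{-k_\eta}^{k_\eta}\cV Y_k(\psi^\lambda(t'))\,dk\,dt'+o(1)\le Cs^2\eta+o(1).
\end{align*}
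This proves \eqref{step}.

Now set
\[
p(t)=\sup_{0<\eta\le\eta_0}\ \limsup_{\lambda\to0}\ \Pb\big(\cN_\eta\cap\{\tau_\eta\le t\}\big),
\]
so that $p(0)=0$. Fix $\eta$ and take $\eta'<\eta$, so that $\tau_{\eta'}\le\tau_\eta$. We split the event $\cN_\eta\cap\{\tau_\eta\le t+s\}$ into two parts.

Suppose first that $\tau_{\eta'}\le t$. Then $\cN_{\eta'}$ occurs. Indeed, either $\tau_{\eta'}<\tau_\eta$, and only the third inequality in \eqref{three} can have caused the earlier stop, or the two times coincide and $\cN_\eta$ implies $\cN_{\eta'}$. This part contributes at most $p(t)$ in the limit $\lambda\to0$.

Suppose next that $\tau_{\eta'}>t$. We apply Lemma \ref{lm:kinetic} at height $\eta'$. The analytic functions involved are equicontinuous on $\{\Im z\ge\eta\}$, and $b_t$ is uniformly close to $1$ outside a compact subset of this half-plane. In view of \eqref{maxprinciple}, we obtain $|b_t|\ge e^{1-K}$ on $\{\Im z\ge\eta\}$, except on an event whose probability vanishes as $\lambda\to0$ and then $\eta'\to0$. Up to that event, this part is contained in $\mathcal E$.

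Letting $\eta'\to0$ and taking the supremum over $\eta$, we conclude that
\[
p(t+s)\le p(t)+Cs^2 .
\]
With $s=T/j$ this gives $p(T)\le CT^2/j$ for all large $j$. Hence $p(T)=0$. \qed

\section{A limit theorem in the weak-coupling regime}\label{sec:limit}

\subsection{Proof of Theorems \ref{th:main} and \ref{th:general}}

We first control the energy. Since $g_H(\psi,W)=-2\int W'\Im(\bar\psi\psi')$, an integration by parts gives
\[
|d_\psi g_H(\psi,V(0))[\phi]|\le C\|\psi\|_{H^1}\|\phi\|_2 .
\]
By \eqref{strichartz} and Gronwall's lemma, $\|\phi_s[V(-s)]\|_2\le C(N_0)$. Thus $|\cL H|\le C\|\psi\|_{H^1}$, with $C$ independent of $\delta$. Apply Lemma \ref{lm:diff} to $H$, stopped when it reaches $1/\delta$. Since $H$ is bounded below, the inequalities of Gronwall and Markov give
\begin{equation}\label{energy}
\limsup_{\lambda\to0}\Pb\Big(\sup_{t\le T}H(\psi^\lambda(t))\ge1/\delta\Big)\le C_T\,\delta .
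\end{equation}

Fix a small $\delta$. Choose $\eta=\eta(\lambda)\to0$ so slowly that $\Pb(\cN_\eta)\to0$ and that the negligible quantities of Section \ref{sec:long} tend to zero. This is possible by Proposition \ref{pr:main}, since it suffices to consider countably many test functions. For $t\le\tau_\eta$, put $\sigma^\lambda(t)=\sigma(\psi^\lambda(t))$. After $\tau_\eta$, continue $(\nu^\lambda,v^\lambda)$ by the diffusion with generator $\cG$, driven by an independent Brownian motion, and define $y^\lambda$ and $\theta^\lambda$ arbitrarily.

The functional $\zeta$ is admissible on $\cK_{\eta_0}$, so the fourth moment bound of Lemma \ref{lm:diff} shows that $(\nu^\lambda,v^\lambda)$ is tight in $C([0,T];\R^2)$. Apply Lemma \ref{lm:diff} to $G\circ\zeta$, with $G\in C_c^\infty(\C_+)$. By Lemmas \ref{lm:limit} and \ref{lm:kinetic}, we may replace $\cL(G\circ\zeta)$ by $\cG G$ in the time integral. Every limit point thus solves the martingale problem for $\cG$. By uniqueness, $(\nu^\lambda,v^\lambda)$ converges in law to the diffusion \eqref{generator}.

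The limit satisfies $\nu(t)\ge\nu_0e^{-CT}>\delta$ if $\delta$ is small. Together with \eqref{energy} and $\Pb(\cN_\eta)\to0$, this gives
\[
\limsup_{\lambda\to0}\Pb(\tau_\eta<T)\le C_T\,\delta .
\]
On the event $\{\tau_\eta=T\}$, the statement about $y^\lambda$ follows from \eqref{position} and $|y^\lambda-X|\le C_*$. Statements (ii), (iii) and (iv) follow there from Lemma \ref{lm:kinetic} and \eqref{three}. Finally, we let $\delta=\delta(\lambda)\to0$ sufficiently slowly. \qed

\subsection{Proof of Theorem \ref{th:static}}

The potential $V(x,\eps t)$ satisfies (A1)--(A3), and its spectrum is $\eps^{-1}S(q,\omega/\eps)$. Let $(\nu,v)$ range over a compact subset of $\{\nu>0,\ v\ne0\}$. The substitution $q=\eps p$ in \eqref{coeff} gives
\[
D=4\pi\eps^2\int p^2\varrho_\nu(\eps p)^2S(\eps p,pv)\,dp ,
\]
so $D$ and $\partial_vD$ are $O(\eps^2)$. In the integrals defining $\Gamma$ and $\Lambda$, replace the variable $q$ by $\omega=(k^2+\nu^2+qv)/\eps$. The integrands are then dominated by $C\langle k\rangle^{-2}\langle\omega\rangle^{-2}$, and $q\to q_*$ as $\eps\to0$. Hence $-\Gamma$ and $\Lambda$ converge uniformly to the right-hand sides of \eqref{KG}, which are locally Lipschitz. By the inequalities of Doob and Gronwall, the diffusion \eqref{generator} converges in probability to $(\bar\nu,\bar v)$, uniformly on $[0,T]$. The claim now follows from Theorem \ref{th:main}(i). \qed

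\section{Appendix A: The diffusion approximation}

\begin{proof}[Proof of Lemma \ref{lm:diff}]
We work in the original time variable. Let $j\ge2$ be an integer, and suppose that $j-2<\tau/\lambda^2$. This event belongs to $\cF_{j-2}$. For $s\in[j,j+1]$, put $\psi^*(s)=\Phi_{s-j+2}\psi(j-2)\in\cK$. Smooth dependence on $\lambda$ gives, in $H^1$,
\[
\psi(s)=\psi^*(s)+\lambda\int_0^{s-j+2}\phi_r[V(s-r)]\,dr+O(\lambda^2),
\]
where $\phi_r$ is computed at $\psi^*(s)$. Therefore
\[
g_F(\psi(s),V(s))=g_F(\psi^*(s),V(s))+\lambda\int_0^{s-j+2}d_\psi g_F(\psi^*(s),V(s))\big[\phi_r[V(s-r)]\big]dr+O(\lambda^2).
\]
The field $V(s)$ is centered and independent of $\cF_{s-1}$. Hence the first term, and the part $r\ge1$ of the integral, have zero conditional expectation given $\cF_{j-2}$. For $r\le1$, the pair $(V(s-r),V(s))$ is independent of $\cF_{j-2}$. Let $\Delta_j=F(\psi(j+1))-F(\psi(j))$. By \eqref{Fdot} and stationarity, $\Delta_j=O(\lambda)$ and
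\begin{align*}
\E[\Delta_j\mid\cF_{j-2}]&=\lambda^2\int_j^{j+1}\cL F(\psi^*(s))\,ds+O(\lambda^3),\\
\E[|\Delta_j|^2\mid\cF_{j-2}]&\le\lambda^2\int_j^{j+1}\cV F(\psi^*(s))\,ds+O(\lambda^3).
\end{align*}
On the right-hand sides, $\psi^*$ may be replaced by $\psi$ at the cost of $O(\lambda^3)$. Define
\[
Z_t=\sum_{2\le j<t/\lambda^2}\mathbf 1_{\{j-2<\tau/\lambda^2\}}\big(\Delta_j-\E[\Delta_j\mid\cF_{j-2}]\big).
\]
Summing over $j$ gives the stated decomposition, since only boundedly many terms at the ends of the interval are miscounted. The bound on the conditional expectation follows in the same way. The terms with $j$ in a fixed residue class modulo $3$ are martingale differences of size $O(\lambda)$. Burkholder's inequality with conditional variances \cite[Theorem 2.11]{HH}, applied to each class, gives the fourth moment bound.
\end{proof}

\section{Appendix B: Rates of change of the soliton parameters}

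We prove \eqref{atQ}. By a Galilean transformation, a translation and a phase rotation, we may take $Q=\nu\sech\nu x$. The spectrum then becomes $S_v(q,\omega)=S(q,\omega+qv)$. Since $\cL$ depends continuously on $R$, we may mollify $V$ in $x$, so that all the variations below are Schwartz functions.

For Schwartz potentials near $Q$, the Jost solutions extend to real $z=k$. Let
\[
r(k)=-(2\pi)^{-1/2}\lim_{x\to\infty}e^{-ikx}m_2(x,k),\qquad f=-\frac1{2\pi}\log(1-2\pi|r|^2).
\]
Then $r(k;Q)=0$ and $r(k;\Phi_t\psi)=e^{-ik^2t}r(k;\psi)$. The classical trace formulas \cite{FT} read
\begin{equation}\label{trace2}
\begin{gathered}
\log b(z)=\langle f,\varphi_z\rangle,\qquad N=2\nu+\langle f,1\rangle,\qquad P=\nu v+\langle f,k\rangle,\\
H=\tfrac12\nu v^2-\tfrac23\nu^3+\langle f,k^2\rangle ,
\end{gathered}
\end{equation}
where $v$ is now measured in the moving frame.

\emph{First variations.} At $Q$ the Jost solutions are
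\[
m=\frac{(z-i\nu\tanh\nu x,\,-iQ)^T}{z+i\nu},\qquad n=\frac{(z+i\nu\tanh\nu x,\,iQ)}{z+i\nu}.
\]
Thus $n_2m_2$ is proportional to $Q^2$. By \eqref{variation} and \eqref{ga}, and because $\nu$ and $v$ are conserved,
\begin{equation}\label{first1}
d\nu[\phi_s[W]]=0,\qquad dv[\phi_s[W]]=-\frac1\nu\int W'Q^2 .
\end{equation}
Let $\Omega=k^2+\nu^2$. Variation of constants, with the row solution $e^{-ikx}(-m_2,m_1)/a$, shows that the variation of $\lim e^{-ikx}m_2$ in the direction $-iWQ$ is
\[
\frac ia\int W'e^{-ikx}m_1m_2=\frac i\Omega\int W'\,(e^{-ikx}Q)' .
\]
Since $\Phi_{-s}Q=e^{-i\nu^2s}Q$, we obtain
\begin{equation}\label{first2}
dr[\phi_s[W]](k)=\frac{i\,e^{-i\Omega s}}\Omega\,\widehat{W''Q}(k).
\end{equation}
We also recall that $|\hat Q(p)|^2=\frac\pi2\sech^2\frac{\pi p}{2\nu}$ and $\int Q^2e^{iqx}dx=2\nu\varrho_\nu(q)$.

\emph{Emission and damping.} The functional $\langle f,\varphi\rangle$ vanishes at $Q$ together with its first derivative. Its second derivative is $2\int\varphi\,\Re(\overline{dr[\phi]}\,dr[\tilde\phi])\,dk$. By \eqref{L}, \eqref{first2} and \eqref{inversion},
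\begin{align*}
\cL\langle f,\varphi\rangle&=\iint\varphi(k)\,\frac{q^4|\hat Q(k-q)|^2}{\Omega^2}\Big(2\Re\int_0^1\!\!\int e^{i(\omega-\Omega)s}S_v(q,\omega)\,d\omega\,ds\Big)dq\,dk\\
&=\iint\varphi(k)\,e_{\nu,v}(k,q)\,dq\,dk .
\end{align*}
Returning to the original frame gives the assertions of \eqref{atQ} on $\log b$. Since $\cL N=0$, the second formula in \eqref{trace2} gives $\cL\nu=-\Gamma$.

\emph{Diffusion.} By \eqref{product}, \eqref{first1} and \eqref{inversion}, we have $[\nu,\nu]=[\nu,v]=0$ and
\begin{equation}\label{Dformula}
[v,v]=4\int_0^1\!\!\iint q^2\varrho_\nu^2\,e^{-i(\omega-qv)s}S(q,\omega)\,dq\,d\omega\,ds=D .
\end{equation}

\emph{Recoil.} Let $(\phi,\tilde\phi)=\Re\int\bar\phi\tilde\phi$ and $L\phi=-\phi''+\nu^2\phi-4Q^2\phi-2Q^2\bar\phi$, so that $\partial_s\phi_s=-iL\phi_s$. The form $(\phi,L\tilde\phi)$ is half the Hessian of $H+\nu^2N$ at $Q$, the coefficient $\nu^2$ being frozen. By \eqref{trace2},
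\[
(\phi,L\tilde\phi)=\frac\nu2\,dv[\phi]\,dv[\tilde\phi]-2\nu\,d\nu[\phi]\,d\nu[\tilde\phi]+\int\Omega\,\Re\big(\overline{dr[\phi]}\,dr[\tilde\phi]\big)\,dk .
\]
We have $g_P(\psi,W)=-\int W'|\psi|^2$, so $d_\psi g_P(Q,W)[\phi_s]=-2(W'Q,\phi_s)$. This vanishes at $s=0$, and its derivative in $s$ is $2(\phi_0[W'],L\phi_s)$. Consequently,
\[
\cL P=2\int_0^1\!\!\int_0^s\E\big(\phi_0[\partial_xV(0)],\,L\phi_{s'}[V(-s)]\big)\,ds'\,ds .
\]
By \eqref{first1}, the discrete part of the Hessian contributes
\[
4\nu\int_0^1s\iint iq^3\varrho_\nu^2\,e^{-i\omega s}S_v\,dq\,d\omega\,ds=\nu\,\partial_vD,
\]
as one sees by differentiating \eqref{Dformula}. For the continuous part, use \eqref{first2} and $\int_0^s\Omega e^{-i\Omega s'}ds'=i(e^{-i\Omega s}-1)$. By \eqref{inversion}, it contributes
\[
2\pi\iint\frac{q^5|\hat Q(k-q)|^2}{\Omega^2}\big(S_v(q,\Omega)-S_v(q,0)\big)\,dq\,dk=\iint q\,e_{\nu,v}\,dq\,dk .
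\]
Here the term containing $S_v(q,0)$ vanishes because it is odd under $(k,q)\mapsto(-k,-q)$. On the other hand, \eqref{trace2} gives $\cL P=\nu\,\cL v+\iint k\,e_{\nu,v}$. Hence
\[
\cL v=\partial_vD+\Lambda .
\]
By the chain rule, $\cL(G\circ\zeta)=\cG G$ at $Q$. This completes the proof of \eqref{atQ}.

\end{document}
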